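\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\hp}{HP^*_{S^1}}
\newcommand{\hpl}{HP^*_{S^1,\mathrm{loc}}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\chr}{char}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Symplectic Cohomologies in All Characteristics}
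\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every recursively enumerable set $\cP$ of primes we construct a Weinstein structure on the ball whose symplectic cohomology over a field vanishes exactly when the characteristic lies in $\cP$. In particular, there is a Weinstein ball whose symplectic cohomology is nonzero over $\Q$ and zero in every positive characteristic. We also find such a ball whose periodic symplectic cohomology vanishes over $\Z$ and over every field. Both results come from realizing any universal localization of the group ring of a finitely presented group at a matrix as the degree zero part of a wrapped Fukaya category.
\end{abstract}

\maketitle

\section{Introduction}

The symplectic cohomology $SH^*(M;\K)$ of a Liouville domain $M$ is a unital ring, defined for any coefficient ring $\K$; see \cite{Se}. Many of its applications depend only on whether it is zero. Vanishing produces closed Reeb orbits and obstructs exact Lagrangians, while non-vanishing shows that $M$ is not flexible. The answer depends on $\K$. Abouzaid and Seidel \cite{AS} constructed Liouville structures on Euclidean space whose symplectic cohomology vanishes in finitely many prescribed characteristics but not over $\Q$. Lazarev and Sylvan \cite{LS} showed how to invert any finite set of primes by passing to a Weinstein subdomain; see also \cite{LST}.

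In these examples characteristic zero is generic: all but finitely many primes behave like $\Q$. Half of this is automatic. If $SH^*(M;\Q)=0$, then the unit of $SH^*(M;\Z)$ is torsion, so $SH^*(M;\F_p)=0$ for almost all $p$. The other half is what one would need in order to carry a vanishing result from characteristic $p$, where Smith theory and power operations are available \cite{SZ,CGG}, back to characteristic zero.

Equivariant Floer theory gives a reason for doubt. Zhao \cite{Zh} defined two periodic versions of symplectic cohomology, $\hp(M)$ and $\hpl(M)$, and proved the localization theorem $\hpl(M)\otimes\Q\cong H^*(M;\Q)((u))$. For the disc she found that $\hpl$ is already $\Q((u))$ with integer coefficients: each multiple cover of the Reeb orbit divides by its multiplicity, and so every prime is inverted. She also showed that $\hp(M)$ vanishes whenever $SH^*(M)$ does. This suggests two questions. Can a compact Weinstein domain invert infinitely many primes in ordinary symplectic cohomology without making it zero? Does $\hp(M)$ detect the non-vanishing of $SH^*(M)$? We answer both.

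By a \emph{Weinstein ball} we mean a Weinstein domain diffeomorphic to a closed ball. A set of integers is \emph{recursively enumerable} if it is the set of inputs on which some Turing machine halts.

\begin{thm}\label{thm:main}
Let $\cP$ be a recursively enumerable set of primes and let $n\geq 7$. There is a Weinstein ball $M$ of dimension $2n$ such that, for every field $\K$,
\[
SH^*(M;\K)=0\quad\Longleftrightarrow\quad \chr\K\in\cP .
\]
If $\cP$ is the set of all primes, then $SH^*(M;\Z)$ is a nonzero vector space over $\Q$.
\end{thm}

The hypothesis on $\cP$ is the natural one for Weinstein domains, as we explain in Remark \ref{rmk:converse}.

\begin{thm}\label{thm:periodic}
For every $n\geq7$ there is a Weinstein ball $M$ of dimension $2n$ with $SH^*(M;\Q)\neq0$, such that $\hp(M;\K)=0$ for $\K=\Z$ and for every field $\K$.
\end{thm}

Together with the localization theorem, this says that neither periodic theory over $\Q$ distinguishes $M$ from the standard ball. Symplectic cohomology in positive characteristic does not do so either.

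Both theorems rest on the following construction. For a ring $R$ and an $r\times s$ matrix $\Sigma$ over $R$, let $R_\Sigma$ be Cohn's universal localization \cite{Co}, that is, the initial ring under $R$ over which $\Sigma$ has a two-sided inverse. We call $s-r$ the \emph{index} of $\Sigma$.

\begin{thm}\label{thm:realize}
Let $G$ be a finitely presented group, $\Sigma$ a matrix over $\Z[G]$ of index $\pm1$, and $n\geq7$. There is a Weinstein ball $M$ of dimension $2n$ with the following property. For every field $\K$, the opposite of the wrapped Fukaya category $\W(M;\K)$ is equivalent to the category of perfect modules over a connective dg algebra $A$ with $H^0(A)=\K[G]_\Sigma$. Consequently:
\begin{enumerate}
\item $SH^*(M;\K)=0$ if and only if $\K[G]_\Sigma=0$;
\item if $\chr\K=0$, then $\hp(M;\K)\cong HP_{n-*}(\K[G]_\Sigma)$.
\end{enumerate}
\end{thm}

\begin{rmk}
The idea of killing an object of the Fukaya category by deleting a Lagrangian disc built from a cell complex is due to \cite{AS,LS}. There the object is a complex of abelian groups, which sees only finitely many primes. Here the cell complex has a large fundamental group, and the matrices are not square. Rings in which a non-square matrix is invertible go back to Leavitt \cite{Le}. Our encoding of a computation by a polynomial is a variant of the tiling method of Lohrey and Steinberg \cite{LoS}. We do not compute the nonzero groups $SH^*(M;\K)$, and we have not tried to optimize the dimension.
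\end{rmk}

The paper is organized as follows. Section \ref{sec:alg} is algebraic. It shows that inverting one matrix over a group ring can force infinitely many elements to be invertible, and that these elements can be produced by a Turing machine. Section \ref{sec:symp} states the results on wrapped Fukaya categories that we use. In Section \ref{sec:constr} we attach to $(G,\Sigma)$ a Legendrian in the cosphere bundle of $S^n$, and from it a Weinstein domain, whose category we compute with constructible sheaves. Theorems \ref{thm:realize} and \ref{thm:main} are proved in Section \ref{sec:van}, and Theorem \ref{thm:periodic} in Section \ref{sec:per}.

\subsection*{Standing Notations}
\ \\
$\bullet$ (Grading) Complexes are cohomologically $\Z$-graded and may be unbounded. A dg algebra is \emph{connective} if its cohomology vanishes in positive degrees. All our Weinstein domains have trivial tangent bundle, and we use the zero background class.\\
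$\bullet$ (Periodic theories) Let $u$ have degree $2$. The periodic homology of an $S^1$-complex $C$ is the homology of $C((u))$, completed in the graded sense as in \cite[Remark 2.6]{Zh}. For the symplectic cochain complex this is $\hp(M;\K)$. For the Hochschild complex $C(A)$ of a dg algebra or category it is $HP_*(A)$.\\
$\bullet$ (Categories) $\W$ denotes the idempotent-complete triangulated envelope of the wrapped Fukaya category. Quotients and pushouts are taken in the homotopical sense and are idempotent completed. $\Sh(N)$ is the derived dg category of sheaves of $\K$-vector spaces on $N$, and $\Loc(N)$ is its subcategory of locally constant objects. The microsupport theory of \cite{KS} applies to unbounded complexes by \cite{RS}.

\section{Universal Localizations of Group Rings}\label{sec:alg}

\subsection{Localization at a matrix}
Let $\Sigma$ be an $r\times s$ matrix over a ring $R$. The ring $R_\Sigma$ is nonzero if and only if there is a nonzero left $R$-module $V$ for which $\Sigma\colon V^s\to V^r$ is bijective. The universal property gives $\K[G]_\Sigma=\K\otimes\Z[G]_\Sigma$. It also gives
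\begin{equation}\label{eqn:tensor}
\K[G_1\times G_2]_{\Sigma_1\oplus\Sigma_2}=\K[G_1]_{\Sigma_1}\otimes_\K\K[G_2]_{\Sigma_2},
\end{equation}
because an element that commutes with an invertible matrix commutes with its inverse.

We also need the derived version; see \cite{Dw,NR}. Let $C$ be a connective dg algebra and $\Sigma$ a matrix over $H^0(C)$. Choose cocycles representing its entries. Define $C[\Sigma^{-1}]$ by freely adjoining matrices $\Sigma',\Sigma''$ of closed generators of degree $0$ and matrices $h',h''$ of generators of degree $-1$, with
\[
dh'=\Sigma\Sigma'-1,\qquad dh''=\Sigma''\Sigma-1 .
\]
This algebra is connective, and $H^0(C[\Sigma^{-1}])=H^0(C)_\Sigma$. The space of choices of a left and a right homotopy inverse is empty or contractible. Hence the modules over $C[\Sigma^{-1}]$ form the full subcategory of those $C$-modules on whose cohomology $\Sigma$ is bijective. Equivalently, $\Perf C[\Sigma^{-1}]$ is the quotient of $\Perf C$ by the cone of $\Sigma$.

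\subsection{Programs}
Fix a Laurent polynomial ring $R=\Z[x_1^{\pm1},\dots,x_l^{\pm1}]$, with $l\geq0$.

\begin{definition}
A \emph{program} over $R$ is a finite directed graph with at least one edge, a base vertex $o$, and a label $f_e\in R[a]$ on each edge $e$. We require that no edge enters $o$, that every vertex can be reached from $o$, and that the edges leaving $o$ have constant labels. The \emph{value} of a nonempty directed path $e_1,\dots,e_m$ starting at $o$ is $f_{e_m}\circ\dots\circ f_{e_1}\in R$.
\end{definition}

For example, take $R=\Z$, one edge $o\to v$ with label $1$, and a loop at $v$ with label $a+1$. The values are $1,2,3,\dots$. This example is all that is needed when $\cP$ is the set of all primes.

\begin{prop}\label{prop:program}
Given a program and an integer $\iota\leq1$, there are a finitely presented group $G$ and a matrix $\Sigma$ over $\Z[G]$ of index $\iota$ with the following property. For every field $\K$, we have $\K[G]_\Sigma\neq0$ if and only if no value of the program is zero in $R\otimes\K$.
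\end{prop}

The proof uses an elementary lemma. In this section, ``countable rank'' means countably infinite rank.

\begin{lem}\label{lem:shift}
Let $V=I\oplus J$, where $I$ and $J$ are free modules of countable rank over a ring $\cO$. Let $\epsilon\colon V\to V$ be an injection with image $J$, or a surjection with kernel $I$. Then $\epsilon$ is a difference of two automorphisms of $V$.
\end{lem}

\begin{proof}
Write $V=\bigoplus_{j\geq0}V_j$, with each $V_j$ a copy of the free module of countable rank. Let $\sigma$ be the forward shift and $\sigma^*$ the backward shift. In the first case $\epsilon=\alpha\sigma$, and in the second $\epsilon=\sigma^*\alpha$, for some automorphism $\alpha$. Separating even and odd $j$ writes each shift as $\nu_1+\nu_2$ with $\nu_1^2=\nu_2^2=0$. This sum equals $(1+\nu_1)-(1-\nu_2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:program}]
Let $G_0$ have generators $x_1,\dots,x_l$, a generator $a_v$ for each vertex, and generators $t_e,d_e,d'_e$ for each edge. For an edge $e\colon v\to w$ put $b_e=t_ea_wt_e^{-1}$. The relations say that the $x_i$ are central, and that $a_v$ commutes with $b_e$, $d_e$ and $d'_e$ for each edge $e$ leaving $v$. Let $\Sigma_0$ be the block sum of the $1\times2$ matrices
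\[
\rho_e=\bigl(\,b_e-f_e(a_v),\ \ d_e-d'_e\,\bigr).
\]
Its index is the number of edges. To lower the index by one, take the free product with a free group on generators $g_1,g_1',g_2,g_2'$, and add the $2\times1$ block with entries $g_1-g_1'$ and $g_2-g_2'$. Repeat until the index is $\iota$. This defines $G$ and $\Sigma$.

\emph{Step 1: a module exists only if no value vanishes.} Let $V\neq0$ be a $\K[G]$-module on which $\Sigma$ is bijective. Let $e\colon v\to w$ be an edge and $g\in R[a]$. We claim that
\begin{equation}\label{eqn:transfer}
g(a_w)\text{ is bijective on }V\quad\Longrightarrow\quad g(f_e(a_v))\text{ is bijective on }V.
\end{equation}
Conjugation by $t_e$ shows that $g(b_e)$ is bijective. This operator and its inverse commute with $b_e-f_e(a_v)$. So $g(b_e)$ is bijective on the cokernel
\[
V_e=V/(b_e-f_e(a_v))V,
\]
where it agrees with $g(f_e(a_v))$. Since $\rho_e$ is bijective, $d_e-d_e'$ induces an isomorphism $V\to V_e$. This isomorphism commutes with $a_v$ and with $R$, which proves \eqref{eqn:transfer}.

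Now take a path from $o$ to $w$. The group element $a_w$ is bijective on $V$. Start from $g=a$ and apply \eqref{eqn:transfer} backwards along the path. We find that the value of the path acts bijectively on $V$. Hence it is nonzero in $R\otimes\K$.

\emph{Step 2: a module exists if no value vanishes.} We may assume that $\K$ is a prime field. The fraction field $L$ of $R\otimes\K$ is then countable. Let $T_v\subset L^\times$ be the set of values of the paths ending at $v$, so that $T_o$ is empty. Let $\cO_v$ be the localization of $L[a]$ at all nonzero polynomials that have no zero in $T_v$. Then $a$ is a unit of $\cO_v$, and $\cO_v$ has countable rank over $L$.

Let $e\colon v\to w$ be an edge. If $g\neq0$ has no zero in $T_w$, then $g\circ f_e$ is nonzero and has no zero in $T_v$. For $v\neq o$ this holds because $T_v\neq\emptyset$ and $f_e(T_v)\subset T_w$. For $v=o$ it holds because $f_e$ is an element of $T_w$. Put $P_e=\cO_v\otimes_L\cO_w$, and write $a=a\otimes1$ and $b=1\otimes a$. This ring is a localization of $L[a,b]$, and it is free of countable rank over both $\cO_v$ and $\cO_w$. By the preceding observation, there is an exact sequence of $\cO_v$-modules
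\begin{equation}\label{eqn:ses}
0\longrightarrow P_e\xrightarrow{\ b-f_e(a)\ }P_e\longrightarrow\cO_v\longrightarrow0 .
\end{equation}

Let $V$ be an $L$-vector space of countable rank, on which the $x_i$ act as scalars. For each vertex $v$, make $V$ a free $\cO_v$-module of countable rank, and let $a_v$ be the action of $a$. For each edge $e\colon v\to w$, choose an $\cO_v$-linear isomorphism $V\cong P_e^{\oplus\N}$, and let $b_e$ be the action of $b$. It commutes with $a_v$. It also makes $V$ a free $\cO_w$-module of countable rank, so $b_e=t_ea_wt_e^{-1}$ for some $L$-linear automorphism $t_e$.

By \eqref{eqn:ses}, the operator $b_e-f_e(a_v)$ is injective, and its image has a complement $J$ that is free of countable rank over $\cO_v$. By Lemma \ref{lem:shift}, there are $\cO_v$-linear automorphisms $d_e,d_e'$ whose difference maps $V$ isomorphically onto $J$. This makes $V$ a $G_0$-module on which every $\rho_e$ is bijective. Finally, the two components of an isomorphism $V\to V^2$ are differences of automorphisms, again by Lemma \ref{lem:shift}. These define the action of the remaining generators.
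\end{proof}

\subsection{Recursively enumerable sets}

\begin{prop}\label{prop:re}
Let $\cP$ be a recursively enumerable set of primes. There is a program over a Laurent polynomial ring $R$ such that, for every field $\K$, some value is zero in $R\otimes\K$ if and only if $\chr\K\in\cP$.
\end{prop}

\begin{proof}
Choose a one-tape Turing machine that halts on the unary input $m\geq 1$ exactly when $m\in\cP$. Its configurations are words in a finite alphabet. This alphabet contains an initial state $\mathsf q$, a halting state $\mathsf h$, the input symbol $\mathsf 1$ and a blank $\square$. Its moves are given by finitely many length-preserving rewriting rules. Thus $m\in\cP$ if and only if, for some $j\geq0$, the word $\mathsf q\mathsf 1^m\square^j$ can be rewritten to a word containing $\mathsf h$.

Let $R$ have variables $x,y,z,w$, and one variable $c_\alpha$ for each letter $\alpha$. For a word $\omega=\alpha_1\cdots\alpha_k$ put $[\omega]=\sum_ic_{\alpha_i}x^{k-i}$. For nonempty words, an equality $x^s[\omega]=x^{s'}[\omega']$ in $R\otimes\K$ implies $\omega=\omega'$.

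Consider the following nondeterministic procedure, acting on a register $a$ with initial value $0$. A \emph{separator} means: apply $a\mapsto x^{-1}a$ any number of times, then apply $a\mapsto ya$.
\begin{enumerate}
\item[(a)] Read a word $\mathsf q\mathsf 1^m\square^j$ with $m\geq1$. For each letter $\alpha$ apply $a\mapsto xa+c_\alpha$, and add $z$ as well if $\alpha=\mathsf 1$. After each letter, apply $a\mapsto a+z(x-1)$ any number of times.
\item[(b)] Repeat the following any number of times. Apply a separator. Then read simultaneously two words $\omega,\omega'$ such that $\omega'$ is obtained from $\omega$ by one rule. For each pair of letters $(\alpha,\alpha')$ apply $a\mapsto xa+c_{\alpha'}-yc_\alpha$.
\item[(c)] Apply a separator. Then read a word containing $\mathsf h$, applying $a\mapsto xa-yc_\alpha$ for each letter $\alpha$. Stop.
\end{enumerate}
The words in (a) and (c), and the words of pairs in (b), form regular languages. So the runs of the procedure are the paths in a finite directed graph with labels in $R[a]$.

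Consider a complete run. Let $\omega_0'$ be the word in (a), let $(\omega_j,\omega_j')$ for $0<j<N$ be the pairs in (b), and let $\omega_N$ be the word in (c). Let $\omega_0$ and $\omega'_N$ be empty. The final content of the register is
\begin{equation}\label{eqn:value}
\sum_{j=0}^Nx^{s_j}y^{N-j}\bigl([\omega_j']-y[\omega_j]\bigr)+z\,x^{s_0}y^Ng(x).
\end{equation}
Here the integers $s_j$ depend on the separators, and $g\in\Z[x]$ satisfies $g(1)=m$.

Suppose that \eqref{eqn:value} is zero in $R\otimes\K$. The part without $z$ gives $\omega_j=\omega'_{j-1}$ for $1\leq j\leq N$. So the run describes a halting computation, and $m\in\cP$. The part containing $z$ gives $m=0$ in $\K$. Since $m$ is prime, $\chr\K=m\in\cP$.

Conversely, let $\chr\K=p\in\cP$, and follow a halting computation with input $p$. In each separator, use $x^{-1}$ as many times as the length of the words. Then all $s_j$ are zero, and the sum in \eqref{eqn:value} cancels. The letters $\mathsf 1$ contribute to $g$ a polynomial which is divisible by $x-1$ modulo $p$. The optional steps in (a) add to $g$ any nonnegative combination of the polynomials $(x-1)x^i$, with $i$ less than the length of the word. So we can arrange that $g=0$ modulo $p$, and then \eqref{eqn:value} is zero.

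It remains to keep the intermediate contents of the register from vanishing. Replace each label $f(a)$ by $f(a-w)+w$. Enter the graph by an edge from $o$ with constant label $w$. Join each stopping vertex to a new terminal vertex by an edge with label $a-w$. The values at the terminal vertex are the elements \eqref{eqn:value}. Every other value is $w$ plus an element not involving $w$, so it is nonzero over every field.
\end{proof}

\section{Symplectic Cohomology and Wrapped Fukaya Categories}\label{sec:symp}

We use four known results. In this section $\K$ is a field.

\medskip\noindent
\textbf{(W1) Closed strings.} For a Weinstein domain $M^{2n}$, the open-closed map
\[
HH_{n-*}(\W(M))\longrightarrow SH^*(M)
\]
is an isomorphism \cite[Theorem 1.4]{CDGG}. It lifts to a map of $S^1$-complexes, and so induces $HP_{n-*}(\W(M))\cong\hp(M)$ \cite{Ga}. Wrapped Floer groups are unital modules over $SH^*(M)$ \cite{Ri}. Therefore $SH^*(M)=0$ if and only if $\W(M)=0$.

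\medskip\noindent
\textbf{(W2) Subdomains.} Let $M'$ be obtained from a Weinstein domain $M$ by attaching Weinstein handles. Then $\W(M)$ is the quotient of $\W(M')$ by the cocores of the new critical handles \cite[Proposition 11.2]{GPS2}. If the cobordism is flexible, these cocores are zero objects, and $\W(M')\simeq\W(M)$; see \cite[Section 6.2]{BEE} and \cite{LS}.

\medskip\noindent
\textbf{(W3) Doubles.} Let $\Lambda$ be a closed Legendrian in the boundary of a Weinstein domain $X$. Gluing two copies of $X$ along the ribbon $D^*\Lambda$ by the identity gives a Weinstein domain $X\cup_\Lambda X$ \cite[Section 3.1]{El}. It is homotopy equivalent to the double mapping cylinder of $X\leftarrow\Lambda\to X$. Its tangent bundle is pulled back from $X$ by the fold map. By \cite[Theorem 1.28]{GPS2}, its category is the pushout
\begin{equation}\label{eqn:pushout}
\W(X\cup_\Lambda X)\simeq\W(X,\Lambda)\sqcup_{\W(T^*\Lambda)}\W(X,\Lambda).
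\end{equation}
The two functors in this pushout may be taken to be equal. Indeed, the involution exchanging the two halves acts on the middle piece $T^*\Lambda\times T^*[0,1]$ by reversing the interval. Under the K\"unneth equivalence \cite[Theorem 1.5]{GPS2} this is a shift functor, since every autoequivalence of $\W(T^*[0,1])\simeq\Perf\K$ is a shift. Shifts commute with exact functors, so they do not affect the pushout.

\medskip\noindent
\textbf{(W4) Sheaves.} Let $\Lambda$ be a closed real analytic Legendrian in the cosphere bundle of $S^n$. Let $\Sh_\Lambda(S^n)$ be the category of sheaves whose microsupport at infinity lies in $\Lambda$. It is compactly generated, and by \cite[Theorem 1.1]{GPS3} there is an equivalence
\[
\W(T^*S^n,\Lambda)^{\mathrm{op}}\simeq\Sh_\Lambda(S^n)^c
\]
with its compact objects. The cotangent fibre at a point off the front of $\Lambda$ corepresents the stalk at that point. The functor $\W(T^*\Lambda)\to\W(T^*S^n,\Lambda)$ corresponds to the left adjoint of microlocalization along $\Lambda$ \cite[Theorem 1.4 and Section 7.4]{GPS3}.

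\section{The Weinstein Domain of a Matrix}\label{sec:constr}

Fix a finitely presented group $G$, an $r\times s$ matrix $\Sigma$ over $\Z[G]$, and $n\geq7$.

\subsection{A Legendrian}
Let $Y_0$ be a finite presentation complex of $G$. Form $Y$ by wedging $s$ two-spheres $S_1,\dots,S_s$ onto $Y_0$ and attaching $r$ three-cells, the $i$-th along the class $\sum_j\Sigma_{ij}[S_j]$ in $\pi_2$. Then $\pi_1(Y)=G$ and $\chi(Y,Y_0)=s-r$. For $V\in\Loc(Y)$ with stalk $V_*$, the cell structure gives
\begin{equation}\label{eqn:cochains}
R\Gamma(Y,Y_0;V)\simeq\mathrm{fib}\bigl(\Sigma\colon V_*^s\to V_*^r\bigr)[-2].
\end{equation}

Let $\D\subset\R^n$ be the closed unit ball, and $\D^\circ$ its interior. Replace $(Y,Y_0)$ by a homotopy equivalent simplicial pair of the same dimensions. By general position, embed it in $\D$ with $Y\cap\partial\D=Y_0$. Take a smooth regular neighbourhood in $\D$, and extend it slightly outside $\D$ along a collar. This gives a compact domain $U\subset\R^n$, whose boundary we may take to be real analytic and transverse to $\partial\D$, with
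\[
U\simeq Y,\qquad (U\cap\D,\ U\cap\partial\D)\simeq(Y,Y_0).
\]
Since $Y$ has codimension at least $4$, the complement of $U$ and the boundary $\partial U$ are connected, and $\pi_1(\partial U)=\pi_1(U)=G$.

Let $\nu$ be the outward unit normal of $\partial U$. Define Legendrians in the cosphere bundle of $\R^n$ by
\[
\Lambda_0=\{(x,-\nu(x))\mid x\in\partial U\},\qquad
\Lambda=\{(x-\nu(x),-\nu(x))\mid x\in\partial U\}.
\]
The second is the image of the first under the geodesic flow for time one. By transversality, the front of $\Lambda$ does not contain $0$. We regard $\Lambda$ as a Legendrian in the cosphere bundle of $S^n=\R^n\cup\{\infty\}$.

\begin{lem}\label{lem:sheaves}
The category of $F\in\Sh_\Lambda(S^n)$ with $F_\infty=0$ is equivalent to $\Loc(U)$. Under this equivalence, the stalk at $0$ corresponds to the functor \eqref{eqn:cochains}, and microlocalization along $\Lambda$ corresponds to the restriction $\Loc(U)\to\Loc(\partial U)$.
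\end{lem}

\begin{proof}
A sheaf in $\Sh_\Lambda(S^n)$ is locally constant off the front. So $F_\infty=0$ holds exactly when $F$ has compact support in $\R^n$. Convolution with $\K_{\D^\circ}$ is an autoequivalence $\Phi$ of $\Sh(\R^n)$, whose inverse is convolution with $\K_\D[n]$. Both preserve compact supports. The functor $\Phi$ quantizes the time one geodesic flow \cite[Example 3.11]{GKS}. It therefore identifies the compactly supported objects of $\Sh_{\Lambda_0}(\R^n)$ with those of $\Sh_\Lambda(\R^n)$, compatibly with microlocalization.

Let $F\in\Sh_{\Lambda_0}(\R^n)$ have compact support. It is locally constant on the interior of $U$, and it vanishes on the connected set $\R^n\setminus U$. The outward conormal is not in its microsupport, so the map from a stalk on $\partial U$ to a nearby interior stalk is an isomorphism. Hence $F$ is the extension by zero of some $V\in\Loc(U)$. Conversely, every such extension lies in $\Sh_{\Lambda_0}(\R^n)$, and its microlocalization along $\Lambda_0$ is $V|_{\partial U}$. Finally,
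\[
\Phi(F)_0=R\Gamma_c(\D^\circ;F)=R\Gamma(U\cap\D,\ U\cap\partial\D;V).\qedhere
\]
\end{proof}

\subsection{The domain and its category}
Choose a Morse function on $S^n$ whose only local maxima are $0$ and $\infty$. It presents $D^*S^n$ as a Weinstein domain with two critical handles, whose cocores are the fibres over $0$ and $\infty$. Let $X$ be the subdomain obtained by deleting these handles. It is homotopy equivalent to $\R^n\setminus\{0\}$. The Legendrian $\Lambda$ misses the boundaries of the two cocores, so the backward Liouville flow carries it and its ribbon into $\partial X$. Set
\[
M_0=X\cup_\Lambda X .
\]
This domain is simply connected and has trivial tangent bundle, because $X$ has these properties and $\Lambda$ is connected.

\begin{prop}\label{prop:category}
For every field $\K$, we have $\W(M_0;\K)^{\mathrm{op}}\simeq\Perf A$, where $A$ is a connective dg algebra with $H^0(A)=\K[G]_\Sigma$.
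\end{prop}

\begin{proof}
The double $D^*S^n\cup_\Lambda D^*S^n$ is obtained from $M_0$ by attaching four critical handles, whose cocores are the fibres over $0$ and $\infty$ in the two halves. Quotients commute with pushouts. So (W2) and (W3) give
\[
\W(M_0)\simeq\mathscr B\sqcup_{\W(T^*\Lambda)}\mathscr B,\qquad
\mathscr B=\W(T^*S^n,\Lambda)\big/\langle T_0^*S^n,\,T^*_\infty S^n\rangle .
\]
By (W4), $\mathscr B^{\mathrm{op}}$ is the category of compact objects of
\[
\{F\in\Sh_\Lambda(S^n)\mid F_0=F_\infty=0\}.
\]
Identify $\Loc(U)$ with modules over the connective algebra $C_*(\Omega U;\K)$, whose $H^0$ is $\K[G]$. By Lemma \ref{lem:sheaves} and \eqref{eqn:cochains}, the displayed category consists of the modules on whose cohomology $\Sigma$ is bijective. Thus
\[
\mathscr B^{\mathrm{op}}\simeq\Perf B,\qquad B=C_*(\Omega U;\K)[\Sigma^{-1}].
\]
By (W4) and Lemma \ref{lem:sheaves}, the functor from $\W(T^*\Lambda)$ is extension of scalars along the natural map $C_*(\Omega\partial U;\K)\to B$. Hence $\W(M_0)^{\mathrm{op}}\simeq\Perf A$, where
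\[
A=B\sqcup_{C_*(\Omega\partial U;\K)}B
\]
is the homotopy pushout of dg algebras.

A homotopy pushout of connective algebras is connective, and its $H^0$ is the ordinary pushout of the rings $H^0$. Here this is $\K[G]_\Sigma\sqcup_{\K[G]}\K[G]_\Sigma$. It equals $\K[G]_\Sigma$, because $\K[G]\to\K[G]_\Sigma$ is an epimorphism of rings.
\end{proof}

\subsection{Making the domain a ball}

\begin{lem}\label{lem:homology}
If $\Sigma$ has index $\pm1$, then $H_n(M_0;\Z)=0$ and $H_{n-1}(M_0;\Z)$ is free.
\end{lem}

\begin{proof}
The inclusion $\Lambda\to X$ is homotopic to the front map
\[
\psi\colon\partial U\to\R^n\setminus\{0\},\qquad\psi(x)=x-\nu(x).
\]
For $t\geq0$, the vector $x-t\nu(x)$ can vanish only if $t=|x|$. Moreover $x$ and $\nu(x)$ are linearly independent near $\partial\D$. So $\psi$ can be deformed through nowhere zero vector fields to $-\nu$ inside $\D$ and to $x$ outside $\D$, with an interpolation near $\partial\D$. The result is the restriction of a vector field on $U$ that points into $U$ along $\partial U\cap\D$, points out of $\D$ along $U\cap\partial\D$, and has no zeros outside $\D^\circ$. The Poincar\'e--Hopf theorem and Lefschetz duality give
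\[
\deg\psi=\chi(U\cap\D,\ \partial U\cap\D)=(-1)^n\chi(Y,Y_0)=\pm1 .
\]
Now consider the Mayer--Vietoris sequence
\[
0\to H_n(M_0)\to H_{n-1}(\Lambda)\to H_{n-1}(X)^{\oplus2}\to H_{n-1}(M_0)\to H_{n-2}(\Lambda)\to0 .
\]
The map $H_{n-1}(\Lambda)=\Z\to\Z^2$ is a split injection. The group $H_{n-2}(\Lambda)\cong H^1(\partial U;\Z)$ is free. The lemma follows.
\end{proof}

\begin{lem}\label{lem:ball}
If $\Sigma$ has index $\pm1$, there is a Weinstein ball $M$ obtained from $M_0$ by attaching a flexible Weinstein cobordism.
\end{lem}

\begin{proof}
We first attach smooth handles of index at most $n$. For a Weinstein domain of dimension $2n$, and for each of the handlebodies below, every class in $\pi_j$ with $j\leq n-1$ is represented by an embedded sphere in the boundary. Its normal bundle can be framed so that a given trivialization of the tangent bundle extends over the handle \cite[Section 6]{KM}.

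Kill $H_2,\dots,H_{n-2}$ in turn by handles of index at most $n-1$. This leaves $H_n$ equal to zero, and it replaces $H_{n-1}$ by an extension of a free group by $H_{n-1}(M_0)$. By Lemma \ref{lem:homology} this extension is free. The manifold is now $(n-2)$-connected, so we can attach $n$-handles along a basis of $H_{n-1}=\pi_{n-1}$. The result $M$ is contractible and has simply connected boundary. It is a ball by the $h$-cobordism theorem.

The extended trivialization extends the almost complex structure of $M_0$ to $M$. By \cite[Theorem 13.1]{CE}, the cobordism from $\partial M_0$ to $\partial M$ carries a flexible Weinstein structure extending that of $M_0$.
\end{proof}

\section{The Vanishing Theorem}\label{sec:van}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $M$ be the ball of Lemma \ref{lem:ball}. It does not depend on $\K$. By (W2) and Proposition \ref{prop:category},
\[
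\W(M;\K)^{\mathrm{op}}\simeq\W(M_0;\K)^{\mathrm{op}}\simeq\Perf A .
\]
This category is zero exactly when the unit of $H^0(A)=\K[G]_\Sigma$ is zero. So (1) follows from (W1).

For (2) we use Goodwillie's theorem \cite[Theorem IV.2.1]{Go}: in characteristic zero, the map from a connective dg algebra to its $H^0$ induces an isomorphism on periodic cyclic homology. Periodic cyclic homology is Morita invariant and is unchanged by passing to the opposite category. So (2) also follows from (W1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:program}, with $\iota=1$, to the program of Proposition \ref{prop:re}. We obtain $G$ and $\Sigma$ such that $\K[G]_\Sigma=0$ exactly when $\chr\K\in\cP$. Theorem \ref{thm:realize} then gives $M$.

Suppose that $\cP$ contains all primes. The symplectic cochain complex over $\Z$ is a complex of free abelian groups, and its reduction modulo each prime is acyclic. So each prime acts bijectively on $SH^*(M;\Z)$. Hence $SH^*(M;\Z)\cong SH^*(M;\Q)\neq0$.
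\end{proof}

\begin{rmk}\label{rmk:converse}
Suppose that $\W(M;\Z)$ is of finite type in the sense of To\"en and Vaqui\'e \cite{TV}. For stably polarized Weinstein domains, and in particular for balls, this follows from the microlocal description of $\W$ as a finite colimit \cite{GPS3,Sh}. Then $\W(M;\Z)$ is Morita equivalent to a homotopy retract of a dg algebra $A'$ that is free on finitely many generators. There are unital maps in both directions between $A'$ and its retract. So $SH^*(M;\F_p)=0$ if and only if $1$ is a coboundary in $A'\otimes\F_p$, and one can search for a primitive. Thus $\{p\mid SH^*(M;\F_p)=0\}$ is recursively enumerable. In this sense Theorem \ref{thm:main} realizes every possible set.
\end{rmk}

\section{Computation of a Periodic Symplectic Cohomology}\label{sec:per}

To prove Theorem \ref{thm:periodic}, we multiply the example that inverts all primes by a second localization, which kills periodic cyclic homology in characteristic zero. Until the final proof, $\K$ is a field of characteristic zero.

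Call an $S^1$-complex $C$ \emph{negligible} if the periodic homology of $C\otimes C'$ vanishes for every $S^1$-complex $C'$. Negligible complexes are closed under cones. If the degree $-1$ operator $\delta_1$ is acyclic on $H^*(C)$, then $C$ is negligible. Indeed, $H^*(C)$ is then free over $\K[\delta_1]/(\delta_1^2)$, and so is $H^*(C)\otimes H^*(C')$. Hence the spectral sequence of the complete $u$-adic filtration has vanishing second page.

Let $G_2=\langle s_1,s_2,s_3\mid s_1^2,s_2^2,s_3^2\rangle$. Map it onto $\Pi=(\Z/2)^2$ by sending the $s_i$ to the three nontrivial elements. The kernel is torsion-free of index $4$, and $G_2$ has Euler characteristic $-1/2$. So the kernel is free of rank $3$. Choose a basis $g_1,g_2,g_3$ of it, and put
\[
\Sigma_2=(g_1-1,\ g_2-1,\ g_3-1).
\]
This matrix has index $2$.

\begin{prop}\label{prop:negligible}
The ring $R_2=\K[G_2]_{\Sigma_2}$ is nonzero, and $HP_*(R_1\otimes R_2)=0$ for every $\K$-algebra $R_1$.
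\end{prop}

\begin{proof}
The matrix $\Sigma_2$ gives a free resolution of the right $\K[G_2]$-module $E=\K[\Pi]$. This module is the direct sum of the four characters $\chi$ of $\Pi$. Let $B_2=\K[G_2][\Sigma_2^{-1}]$, so that $\Perf B_2$ is the quotient of $\Perf\K[G_2]$ by $E$. Every object of the thick subcategory generated by $E$ has finite-dimensional cohomology, and $\K[G_2]$ does not. So $B_2\neq0$, and therefore $R_2=H^0(B_2)\neq0$.

Let $\mathscr E$ be the derived endomorphism algebra of $E$. Keller's localization theorem \cite{Ke} gives an exact triangle of $S^1$-complexes
\begin{equation}\label{eqn:keller}
C(\mathscr E)\longrightarrow C(\K[G_2])\longrightarrow C(B_2).
\end{equation}
We show that $C(B_2)$ is negligible.

The groups $\Ext^*(E,E)$ lie in degrees $0$ and $1$, and $\Ext^0(E,E)=S:=\K^4$. In a minimal model that is strictly unital over $S$, any product of elements of degree $1$ has degree $2$, so it vanishes. Hence $\mathscr E$ is the square-zero extension of $S$ by $\Ext^1(E,E)$. Give $S$ weight zero and $\Ext^1(E,E)$ weight one. By the Cartan homotopy formula for the Euler derivation, Connes' operator is acyclic on Hochschild homology in positive weights \cite[Section 4.1]{Lo}. So $C(S)\to C(\mathscr E)$ has negligible cone.

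The complex $C(\K[G_2])$ splits over conjugacy classes, and the summand of $g$ has the homology of the centralizer of $g$ \cite{Bu}. If $g$ has infinite order, its centralizer is infinite cyclic. Connes' operator $H_0\to H_1$ sends $1$ to the class of $g$, so it is an isomorphism. There are four classes of elements of finite order, those of $1,s_1,s_2,s_3$, and each contributes $\K$ in degree zero. Let $C^{\mathrm{fin}}$ be their sum. Then the projection $C(\K[G_2])\to C^{\mathrm{fin}}$ has negligible cone.

The composite $C(S)\to C(\mathscr E)\to C(\K[G_2])\to C^{\mathrm{fin}}$ sends the idempotent of $\chi$ to the Hattori--Stallings rank of $\chi$. The module $\chi$ has the projective resolution
\[
0\to\bigoplus_{i=1}^3\frac{1-\chi(s_i)s_i}{2}\,\K[G_2]\to\K[G_2]\to\chi\to0 .
\]
So its rank is $-\frac12[1]+\frac12\sum_i\chi(s_i)[s_i]$. Up to rescaling columns, these four vectors form the character table of $\Pi$, which is invertible. Hence the composite is a quasi-isomorphism. It follows that the first map in \eqref{eqn:keller} has negligible cone, as claimed.

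Finally, $C(R_1\otimes B_2)\simeq C(R_1)\otimes C(B_2)$ as $S^1$-complexes \cite{Ka}. Thus $HP_*(R_1\otimes B_2)=0$. The algebra $R_1\otimes B_2$ is connective, with $H^0=R_1\otimes R_2$. Goodwillie's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Apply Proposition \ref{prop:program}, with $\iota=-1$, to the program with values $1,2,3,\dots$. We obtain $G_1$ and $\Sigma_1$ such that $\K[G_1]_{\Sigma_1}\neq0$ exactly when $\chr\K=0$. Put $G=G_1\times G_2$ and $\Sigma=\Sigma_1\oplus\Sigma_2$. This matrix has index $1$. Let $M$ be the ball given by Theorem \ref{thm:realize}.

Suppose that $\chr\K=0$. By \eqref{eqn:tensor} and Proposition \ref{prop:negligible}, the ring $\K[G]_\Sigma$ is nonzero and its periodic cyclic homology vanishes. So $SH^*(M;\K)\neq0$ and $\hp(M;\K)=0$.

Suppose that $\chr\K>0$. Then $\K[G]_\Sigma=0$ by \eqref{eqn:tensor}, so $SH^*(M;\K)=0$. Hence $\hp(M;\K)=0$ by \cite[Corollary 2.4]{Zh}.

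As in the proof of Theorem \ref{thm:main}, the map from integral to rational symplectic cochains is a quasi-isomorphism. It is a map of $S^1$-complexes, so it induces an isomorphism on periodic homology, by the argument of \cite[Proposition 2.3]{Zh}. Therefore $\hp(M;\Z)\cong\hp(M;\Q)=0$.
\end{proof}

\end{document}
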